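\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Eint}{\mathcal E_{\mathrm{int}}}
\newcommand{\bx}{\mathbf x}
\newcommand{\bh}{\mathbf h}
\newcommand{\be}{\mathbf e}
\newcommand{\Real}{\operatorname{Re}}

\title{The inviscid limit of 2D Navier--Stokes\\ beyond a self-similar vortex collapse}
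\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine the vanishing-viscosity behavior of the unforced two-dimensional Navier--Stokes equations through and after a point-vortex collapse. The initial vorticity is a fixed sum of four Dirac masses, taken from a nonempty open subset of the self-similarly collapsing configurations. The vortices approach to a distance of order $\nu^a\gg\sqrt\nu$ and then separate along a self-similar burst, rotated by an angle proportional to $|\log\nu|$. Hence the inviscid limit exists up to the collapse time and at no later time, and its limit points form a circle. The energy carried to low frequencies by the collapse is returned in full by the burst.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

What does a slightly viscous fluid do after its vortices collide? For initial vorticity consisting of finitely many Dirac masses, Gallay \cite{Ga11} proved that the Navier--Stokes solution converges to the point-vortex motion on every time interval free of collisions. Collisions do occur, and Novikov and Sedov \cite{NS79} predicted that they move energy to large scales. Nguyen followed the viscous solution to within a time $\nu^\gamma$, $\gamma<1$, of a three-vortex collapse \cite{Ng1}, showed that the collapse amplifies small perturbations \cite{Ng2}, and proved the predicted inverse transfer \cite{Ng3}. These results stop before the collision. Continuation, uniqueness and selection beyond it are raised as questions in \cite{Ng3}.

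The inviscid equations do not decide these questions. The vortices may stay merged, or they may burst out of the collision point with any orientation \cite{GP22}. Selection has been studied for Euler-$\alpha$ vortices \cite{GS16}, for point vortices with noise \cite{GRV24}, and for ordinary differential equations with a non-Lipschitz point \cite{DM21,DMR24}. For the Navier--Stokes equations, Dolce and Tirotta \cite{DT26} obtained a burst as an inviscid limit, starting from vortices whose initial separation tends to zero with the viscosity. A different line of work concerns nonuniqueness for vorticity in $L^p$; see \cite{ACM25,Ch26,Co26,HQSZ26} and the references there. To our knowledge, the inviscid limit from fixed point-vortex data has not been described after any collapse.

We give such a description for four vortices. We consider
\begin{equation}\label{eq:NS}
\partial_t\omega^\nu+u^\nu\cdot\nabla\omega^\nu=\nu\Delta\omega^\nu,\qquad
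u^\nu=K*\omega^\nu,\qquad
\omega^\nu(0)=\sum_k\Gamma_k\delta_{z_k^0}
\end{equation}
on $\R^2=\CC$, where $K(x)=x^\perp/(2\pi|x|^2)=i/(2\pi\bar x)$. The circulations $\Gamma_k\ne0$ and the distinct points $z_k^0$ do not depend on $\nu$. This problem has a unique global solution \cite{GG05}. With $g_k=\Gamma_k/2\pi$ and $z_{kj}=z_k-z_j$, the point-vortex system and its Hamiltonian are
\begin{equation}\label{eq:PV}
\dot z_k=X_k(z):=i\sum_{j\ne k}\frac{g_j}{\bar z_{kj}},\qquad
\cH(z)=-\frac1{2\pi}\sum_{j<k}\Gamma_j\Gamma_k\log|z_{kj}|.
\end{equation}

Let $\mathscr C\subset\R^4\times\CC^4$ be the set of pairs $(\Gamma,z^0)$, indexed by $k=0,1,2,3$, such that $X(z^0)=(-\frac12+i\beta_-)z^0$ for some $\beta_-\in\R$. These are the configurations that collapse self-similarly at time $1$, along
\[
z^-(t)=(1-t)^{1/2-i\beta_-}z^0,\qquad 0\le t\le1.
\]
Antisymmetry of the interaction gives, for every $z$,
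\begin{equation}\label{eq:virial}
\sum_kg_kX_k(z)=0,\qquad \sum_kg_k\bar z_kX_k(z)=i\sum_{j<k}g_jg_k.
\end{equation}
Consequently $\sum g_kz_k^0$, $\sum g_k|z_k^0|^2$ and $\sum_{j<k}g_jg_k$ all vanish on $\mathscr C$.

\paragraph{Notation.}
The heat kernel is $H_t^\nu(x)=(4\pi\nu t)^{-1}e^{-|x|^2/(4\nu t)}$, and $d(z)=\min_{j\ne k}|z_{kj}|$. Constants in $\lesssim$ and $O(\cdot)$ may depend on the configuration and on a fixed final time $T$, but not on $\nu$ or $t$. We write $A\asymp B$ if $A\lesssim B\lesssim A$. For $\xi\in\CC$, the symbol $\xi^2$ is the complex square.

\section{Main results}

\begin{theorem}
There is a nonempty relatively open set $\mathscr U\subset\mathscr C$ with the following property. Let $(\Gamma,z^0)\in\mathscr U$. Then $\beta_->0$, and there are an exponent $a\in(0,\frac1{2000})$ and an expanding solution
\[
z^+(t)=(t-1)^{1/2+i\beta_+}\zeta,\qquad t>1,\quad\beta_+>0,
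\]
of \eqref{eq:PV} for which the following holds. Set
\begin{equation}\label{eq:phase}
\theta_\nu=2a(\beta_-+\beta_+)\,|\log\nu|.
\end{equation}
For every $T>1$ and all small $\nu$ there is a continuous curve $y^\nu:[0,T]\to\CC^4$ such that the solution of \eqref{eq:NS} satisfies
\begin{gather}
\sup_{0<t\le T}\Bigl\|\omega^\nu(t)-\sum_k\Gamma_kH_t^\nu(\cdot-y_k^\nu(t))\Bigr\|_{L^1}\le\nu^{9/10},\label{eq:mainL1}\\
|y_j^\nu(t)-y_k^\nu(t)|\asymp|t-1|^{1/2}+\nu^a\qquad(j\ne k,\ 0\le t\le T),\label{eq:maindist}\\
\sup_{0\le t\le1}|y^\nu(t)-z^-(t)|+\sup_{1<t\le T}|y^\nu(t)-e^{i\theta_\nu}z^+(t)|\longrightarrow0\qquad(\nu\to0).\label{eq:mainlimit}
\end{gather}
\end{theorem}

Viscosity therefore selects the number, the strengths and the shape of the outgoing vortices. It does not select their orientation.

\begin{corollary}\label{cor:nolimit}
Let $(\Gamma,z^0)\in\mathscr U$. For $0\le t\le1$, the vorticity $\omega^\nu(t)$ converges weakly to $\sum_k\Gamma_k\delta_{z_k^-(t)}$. For every $t>1$, it has no limit in the sense of distributions as $\nu\to0$. Its limit points are exactly the distinct measures
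\[
\sum_k\Gamma_k\delta_{e^{i\theta}z_k^+(t)},\qquad\theta\in\R/2\pi\mathbb Z,
\]
and it converges along $\nu_n\to0$ if and only if $e^{i\theta_{\nu_n}}$ converges.
\end{corollary}

In particular, Gallay's convergence theorem cannot be extended past collisions by any rule of continuation.

The theorem also decides whether the inverse transfer persists for these configurations. The nonlinear energy flux from frequencies above $N$ to frequencies below $N$ is
\[
\Pi_N^\nu(t)=\frac1{(2\pi)^2}\Real\int_{|\xi|>N}
\overline{\widehat{u^\nu}}\cdot\widehat{(u^\nu\cdot\nabla)u^\nu}\dd\xi,
\qquad \widehat f(\xi)=\int e^{-ix\cdot\xi}f\dd x.
\]

\begin{corollary}\label{cor:energy}
Let $(\Gamma,z^0)\in\mathscr U$. Then $\cH(z^0)<0$. If $h_\nu\to0^+$, $N_\nu^2h_\nu\to\infty$ and $\nu^aN_\nu\to0$, then
\[
\int_{1-h_\nu}^1\Pi^\nu_{N_\nu}\dd t\longrightarrow|\cH(z^0)|,\qquad
\int_1^{1+h_\nu}\Pi^\nu_{N_\nu}\dd t\longrightarrow-|\cH(z^0)|.
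\]
\end{corollary}

The first limit is the four-vortex counterpart of the theorem in \cite{Ng3}. The second shows that an equal direct transfer follows it, across the same range of cutoffs.

Our mechanism uses an unstable mode that three vortices do not have. The inviscid limit after the three-vortex collapse of \cite{Ng3} remains open. We have not optimized the numerical exponents.

\section{Ideas of the proof}

Vortex cores have radius $\sqrt\nu$, and no perturbative description is available once they overlap. We choose a collapse that viscosity destroys long before this happens.

Each core is deformed by the strain of the others. Section~\ref{sec:PDE} shows that the centers consequently obey
\[
\dot y=X(y)+(\nu t)^2Y(y)+O(\nu^{12/5}t^{-1/2})
\]
with an explicit vector field $Y$. Such a correction was derived for a dipole by Dolce and Gallay \cite{DG24}; see \cite{DT26} for long-time estimates on triangles. We need it along a trajectory that is not known in advance, and with no exponential loss in the number of turns. A comparison with the heat equation shows that each core dissipates at most as much energy as a Gaussian. The energy identity then keeps the cores nearly Gaussian, and one test function gives their quadrupole moments.

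Modulo similarities, a self-similar motion is an equilibrium of \eqref{eq:PV}. In Section~\ref{sec:ODE} we find a collapsing equilibrium $P$ whose instability rate $\gamma$ is much larger than its contraction rate $b_-$. One branch of its strong unstable manifold ends at a stable expanding equilibrium $Q$, and $Y$ pushes the solution onto that branch. The example is a strong vortex with three weak satellites. For it, the second identity in \eqref{eq:virial} yields a monotone quantity, which reduces the construction to the study of an explicit function of two variables.

The viscous displacement grows like $\nu^2e^{\gamma\tau}$, while the size of the configuration decreases like $e^{-b_-\tau}$. The passage from $P$ to $Q$ thus occurs at size $\nu^a$ with $a=2b_-/\gamma$. The vortices turn through an angle $2a\beta_-|\log\nu|$ on the way in and $2a\beta_+|\log\nu|$ on the way out. This gives \eqref{eq:phase}.

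\section{The viscous correction to the point-vortex system}\label{sec:PDE}

In this section the number of vortices and the initial configuration are arbitrary. We define
\begin{equation}\label{eq:Y}
S_k(z)=\sum_{j\ne k}\frac{g_j}{z_{kj}^2},\qquad
\overline{Y_k(z)}=-i\kappa\sum_{j\ne k}\frac{g_j}{z_{kj}^3}
\Bigl(\frac{\bar S_k}{g_k}+\frac{\bar S_j}{g_j}\Bigr),
\end{equation}
where $\kappa>0$ is the universal constant in \eqref{eq:kappa}.

\begin{proposition}\label{prop:PDE}
Fix $T>0$. For small $\nu$ there are a time $T_\nu\in(0,T]$ and a continuous curve $y$ with $y(0)=z^0$, of class $C^1$ for $t>0$, such that on $(0,T_\nu]$ we have $d(y)\ge\frac12\nu^{1/1600}$ and
\[
|\dot y-X(y)-(\nu t)^2Y(y)|\le\nu^{12/5}t^{-1/2},\qquad
\Bigl\|\omega^\nu-\sum_k\Gamma_kH_t^\nu(\cdot-y_k)\Bigr\|_{L^1}\le\nu^{9/10}.
\]
Moreover, either $T_\nu=T$ or $d(y(T_\nu))\le2\nu^{1/1600}$.
\end{proposition}

\subsection{The vortex profiles}

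As in \cite{GG05,Ga11}, we write $\omega^\nu=\sum\Gamma_k\varrho_k$, where $\varrho_k$ solves the advection--diffusion equation with velocity $u^\nu$ and datum $\delta_{z_k^0}$. For $t>0$ it is a smooth, rapidly decreasing probability density. We set
\[
z_k(t)=\int x\varrho_k\dd x,\qquad \varepsilon=\sqrt{\nu t},\qquad
\rho_k(t,\xi)=\varepsilon^2\varrho_k(t,z_k+\varepsilon\xi),\qquad v_k=\rho_k-G,
\]
where $G=(4\pi)^{-1}e^{-r^2/4}$ and $r=|\xi|$. Thus $\int\xi\rho_k=0$. We also have $K*G=\Omega(r)\xi^\perp$ with $\Omega=(1-e^{-r^2/4})/(2\pi r^2)$.

For a test function $\chi(t,\xi)$, the equation for $\varrho_k$ reads
\begin{equation}\label{eq:weak}
t\frac{\dd}{\dd t}\int\chi\rho_k
=\int\Bigl[t\partial_t\chi+\Delta\chi-\frac\xi2\cdot\nabla\chi
+\Bigl(\frac{\Gamma_k}\nu K*\rho_k+U_k\Bigr)\cdot\nabla\chi\Bigr]\rho_k,
\end{equation}
where
\[
U_k(t,\xi)=\frac t\varepsilon\Bigl(\sum_{j\ne k}\Gamma_j(K*\varrho_j)(z_k+\varepsilon\xi)-\dot z_k\Bigr).
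\]

We use two known results. The first is the main estimate of \cite{Ga11}. Fix $t_0\in(0,T)$ such that \eqref{eq:PV} has no collision on $[0,t_0]$. On this interval, for small $\nu$, the profiles differ from $G$ by $O(\nu t)$ in $L^2(e^{c|\xi|}\dd\xi)$ for some $c>0$, when centered on curves exponentially close to the point vortices. Moving to the centers of mass shifts $\xi$ by $O(\nu t)$. Hence, with a smaller $c$,
\begin{equation}\label{eq:Gallay}
\int e^{c|\xi|}|v_k|\lesssim\nu t,\qquad d(z(t))\gtrsim1\qquad(0<t\le t_0).
\end{equation}

The second is a comparison principle \cite{ALT90,GGL05}. Let $f^*$ be the radially decreasing rearrangement of $f\ge0$, and write $f\prec g$ if $\int_Bf^*\le\int_Bg^*$ for every centered disc $B$. A nonnegative solution of the advection--diffusion equation with smooth, bounded, divergence-free velocity satisfies $\varrho(t)\prec H^\nu_{t-s}*\varrho(s)^*$ for $s<t$.

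\begin{lemma}\label{lem:rearr}
For $t>0$, $1\le p\le\infty$ and every nondecreasing function $\mathsf k$ for which the integrals converge,
\[
\|\rho_k\|_p\le\|G\|_p,\qquad\int\rho_k\log\rho_k\le\int G\log G,\qquad
\iint\mathsf k(|\xi-\xi'|)(\rho_k\otimes\rho_k-G\otimes G)\ge0.
\]
Moreover, $|z_k|\lesssim\nu^{-1/2}$ and $\int r^4\rho_k\lesssim\nu^{-4}$ on $(0,T]$.
\end{lemma}

\begin{proof}
Since $H^\nu_{t-s}*\varrho_k(s)^*\prec H^\nu_{t-s}$, letting $s\to0$ gives $\rho_k\prec G$. The masses agree, so the first two claims are the Hardy--Littlewood--P\'olya inequality.

Let $\mathbf1_B$ be the indicator of a centered disc. The Riesz rearrangement inequality and the relation $\rho_k^*\prec G$ give
\[
\int\rho_k(\mathbf1_B*\rho_k)\le\int\rho_k^*(\mathbf1_B*\rho_k^*)
\le\int G(\mathbf1_B*\rho_k^*)\le\int G(\mathbf1_B*G),
\]
because convolutions of radially decreasing functions are radially decreasing. Integration in the radius of $B$ against $\mathrm d\mathsf k$ proves the third claim.

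Finally, the bound
\begin{equation}\label{eq:BS}
\||x|^{-1}*f\|_\infty\lesssim\|f\|_1^{1/2}\|f\|_\infty^{1/2}
\end{equation}
gives $\|u^\nu\|_\infty\lesssim\varepsilon^{-1}$. Thus $M=\int|x-z_k^0|^4\varrho_k$ satisfies $\dot M\lesssim\varepsilon^{-1}M^{3/4}+\nu M^{1/2}$, and so $M^{1/4}\lesssim\sqrt{t/\nu}$. The last two claims follow.
\end{proof}

\subsection{Stability and confinement of the cores}

We set
\[
R=\nu^{-1/100},\qquad\lambda=R^{1/16},\qquad
\cA(t)=\max_k\int(1+r^2)|v_k|,\qquad m(t)=\max_k\int_{r>R}\rho_k.
\]
Let $T_\nu\le T$ be the largest time such that $d(z)\ge\lambda^{-1}$ on $[0,T_\nu]$. We shall prove that
\begin{equation}\label{eq:boot}
\cA(t)\le\nu R^{5/2},\qquad m(t)\le\nu^{20}
\end{equation}
on $(0,T_\nu]$. By \eqref{eq:Gallay}, this holds on $(0,t_0]$. In the next three lemmas we assume it on an interval $(0,t_1]$ with $t_0\le t_1\le T_\nu$, and we work on that interval. The Cauchy--Schwarz inequality and Lemma~\ref{lem:rearr} then give
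\begin{equation}\label{eq:tail}
\int_{r>R}(1+r^2)(\rho_k+G)\lesssim\nu^8.
\end{equation}

We define the quadrupole moments, the stream function of the strain, and the interaction energy by
\[
q_k=\int\xi^2\rho_k,\qquad\psi_k=-\frac t2\Real(S_k\xi^2),\qquad
\Eint=-\sum_{j<k}\frac{\Gamma_j\Gamma_k}{2\pi}\iint\log|x-x'|\,\varrho_j\otimes\varrho_k.
\]
Since $G$ is radial, $|q_k|\le\cA$.

\begin{lemma}\label{lem:multipole}
The following expansions hold:
\begin{align}
\dot{\bar z}_k&=\overline{X_k(z)}-i\varepsilon^2\sum_{j\ne k}g_j\frac{q_k+q_j}{z_{kj}^3}
+O(\nu^{3/2}R^4\cA+\nu^7t^{-1/2}),\label{eq:center}\\
U_k&=\nabla^\perp\psi_k+O(\nu^{1/2}R^3)\qquad\text{for }r\le2R,\label{eq:strain}\\
\Eint&=\cH(z)+O(\nu\lambda^2\cA+\nu^7)\qquad\text{for }t\ge t_0.\label{eq:Eint}
\end{align}
\end{lemma}

\begin{proof}
Since $K$ is odd, the self-induced velocity does not move the center. Therefore
\[
\dot{\bar z}_k=-i\sum_{j\ne k}g_j\iint\frac{\rho_k(\xi)\rho_j(\xi')}{z_{kj}+\varepsilon(\xi-\xi')}\dd\xi\dd\xi'.
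\]
By \eqref{eq:BS}, the complement of the bidisc $\{|\xi|,|\xi'|\le R\}$ contributes $O(m/\varepsilon)$. On the bidisc we expand the kernel to second order in $\xi-\xi'$. The remainder is holomorphic, vanishes at the origin, and is $O(\varepsilon^3\lambda^4R^3)$. Its integral against $G\otimes G$ over the bidisc is zero, so it contributes $O(\varepsilon^3\lambda^4R^3\cA)$. By \eqref{eq:tail}, we may integrate the Taylor polynomial over all of $\CC^2$ at a cost $O(\lambda^3\nu^8)$. The profiles are centered, and \eqref{eq:center} follows.

For \eqref{eq:strain} we fix $|\xi|\le2R$ and integrate only in $\xi'$. The region $|\xi'|>R$ contributes a velocity $O(\sqrt m/\varepsilon)$, again by \eqref{eq:BS}. On $|\xi'|\le R$ we expand to first order, with remainder $O(\varepsilon^2\lambda^3R^2)$. Subtracting \eqref{eq:center} gives $\bar U_k=itS_k\xi+O(\nu^{1/2}R^3)$, which is \eqref{eq:strain}.

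For \eqref{eq:Eint} we expand $\log|z_{kj}+\varepsilon(\xi-\xi')|$ to first order on the bidisc. The remainder is the real part of a holomorphic function and is $O(\varepsilon^2\lambda^2|\xi-\xi'|^2)$, so it contributes $O(\nu\lambda^2\cA)$. The terms outside the bidisc are $O(\nu^{-1/2}\nu^8)$, by $|\log s|\le s+s^{-1}$, Lemma~\ref{lem:rearr} and \eqref{eq:tail}.
\end{proof}

The next lemma controls the shape of the cores by the deficit in the Riesz inequality. For this general idea, see \cite{YY22,Me25}.

\begin{lemma}\label{lem:energy}
We have $\cA\lesssim\nu R^{9/4}$.
\end{lemma}

\begin{proof}
Let $\bar\cA=\sup_{(0,t_1]}\cA$ and
\[
D_k=\iint\log|\xi-\xi'|\,(\rho_k\otimes\rho_k-G\otimes G)\ge0.
\]
The energy $-\frac1{4\pi}\iint\log|x-x'|\,\omega^\nu\otimes\omega^\nu$ has derivative $-\nu\|\omega^\nu\|_2^2$. Up to a constant, it equals $\Eint-\frac1{4\pi}\sum\Gamma_k^2(D_k+\log\varepsilon)$. Since $\|\rho_k\|_2^2\le\|G\|_2^2=1/8\pi$, we obtain
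\[
\frac{\dd}{\dd t}\Bigl(\sum_k\frac{\Gamma_k^2}{4\pi}D_k-\Eint\Bigr)
=\nu\|\omega^\nu\|_2^2-\sum_k\frac{\Gamma_k^2}{8\pi t}
\le C\nu\sum_{j\ne k}\int\varrho_j\varrho_k.
\]
The right side is $O(t^{-1}e^{-c'/\varepsilon})$ for $t\le t_0$, by \eqref{eq:Gallay}, and it is $O(m)$ for $t\ge t_0$. By \eqref{eq:Gallay}, both $D_k$ and $\Eint-\cH(z)$ tend to zero as $t\to0$. Since $X$ preserves $\cH$, the expansion \eqref{eq:center} gives
\[
\Bigl|\frac{\dd}{\dd t}\cH(z)\Bigr|\lesssim\lambda|\dot z-X(z)|\lesssim\nu\lambda^4\cA+\nu^6t^{-1/2}.
\]
Integrating from $0$ and using \eqref{eq:Eint}, we find
\begin{equation}\label{eq:D}
D_k\lesssim\nu\lambda^4\bar\cA+\nu^6\qquad(t\ge t_0).
\end{equation}

The function $\mathsf k(s)=\log s-\min(s,2R)^2/(8R^2)$ is nondecreasing. Lemma~\ref{lem:rearr}, the centering and \eqref{eq:tail} therefore yield
\[
8R^2D_k\ge\iint\min(|\xi-\xi'|,2R)^2(\rho_k\otimes\rho_k-G\otimes G)\ge2\int r^2v_k-C\nu^8.
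\]
The entropy inequality of Lemma~\ref{lem:rearr} now bounds the relative entropy:
\[
I_k:=\int\rho_k\log\frac{\rho_k}G\le\frac14\int r^2v_k\le R^2D_k+C\nu^8.
\]
The weighted Pinsker inequality \cite{BV05} states that, for $w\ge0$,
\[
\int w|v_k|\le\Bigl(\frac32+\log\int e^{2w}G\Bigr)\Bigl(I_k^{1/2}+\frac12I_k\Bigr).
\]
We apply it with $w=(1+r^2)/16$ and note that $I_k\le\cA\le1$. Together with \eqref{eq:D} and \eqref{eq:Gallay}, this gives $\bar\cA^2\lesssim\nu R^2\lambda^4\bar\cA+\nu^2$. Since $\lambda^4=R^{1/4}$, the lemma follows.
\end{proof}

To bound the escaping mass we use a moment of high order, as in \cite{ISG99}, with a corrector that removes the strain.

\begin{lemma}\label{lem:confine}
For small $\nu$ we have $m\le\nu^{21}$.
\end{lemma}

\begin{proof}
By \eqref{eq:Gallay} it suffices to consider $t\ge t_0$. We omit the index $k$ and set $n=13000$ and $r_R=\min(r,R)$. Let $\Phi=R^n\Phi_0(r/R)$, where $\Phi_0$ is smooth and nondecreasing, equals $s^n$ for $s\le1$, and is constant for $s\ge2$. Then $\Phi\asymp r_R^n$ and $\nabla\Phi=F(r)\xi$, with $|F'|\lesssim r_R^{n-3}$.

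We define $\Phi_1=\nu F\psi/(\Gamma\Omega)$. It is supported in $\{r\le2R\}$ and satisfies
\begin{equation}\label{eq:cancel}
\frac\Gamma\nu(K*G)\cdot\nabla\Phi_1+\nabla^\perp\psi\cdot\nabla\Phi=0.
\end{equation}
On its support $\Omega^{-1}\lesssim R^2$, and \eqref{eq:center} gives $|S|+|\dot S|\lesssim\lambda^4$. Hence
\[
|\Phi_1|+|\partial_t\Phi_1|+(1+r)|\nabla\Phi_1|+|\Delta\Phi_1|\lesssim\nu R^3(1+\Phi).
\]

We use $\chi=1+\Phi+\Phi_1\asymp1+\Phi$ in \eqref{eq:weak} and set $M=\int\chi\rho$. By \eqref{eq:cancel}, \eqref{eq:strain} and the bound $\|K*v\|_\infty\lesssim\cA^{1/2}$, the right side of \eqref{eq:weak} equals
\[
O(M)+\frac\Gamma\nu\int\rho\,(K*\rho)\cdot\nabla\Phi
=O(M)+\frac\Gamma\nu\int v\,(K*v)\cdot\nabla\Phi.
\]
Here we used that $K*G$ is orthogonal to $\nabla\Phi$ and that $G\nabla\Phi$ is a gradient.

We symmetrize the last integral. For $r'=|\xi'|\le r$,
\[
\bigl|K(\xi-\xi')\cdot(F(r)\xi-F(r')\xi')\bigr|
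=|K(\xi-\xi')\cdot\xi'|\,|F(r)-F(r')|\lesssim r'r_R^{n-3}.
\]
The last term is therefore at most a constant times
\[
\frac\cA\nu\int r_R^{n-3}(\rho+G)\lesssim M+R^{5n/6},
\]
because $R^{5/2}s^{n-3}\le s^n+R^{5n/6}$ for $s\ge0$. Since $M(t_0)\lesssim1$, Gronwall's inequality gives $M\lesssim R^{5n/6}$. Thus $m\lesssim R^{-n/6}=o(\nu^{21})$.
\end{proof}

Lemmas~\ref{lem:energy} and \ref{lem:confine} strictly improve \eqref{eq:boot}. By continuity, \eqref{eq:boot} and all its consequences hold on $(0,T_\nu]$.

\subsection{The quadrupole moments}

Let $\Theta=G/(2\Omega)=(r^2/4)/(e^{r^2/4}-1)$. Since $\frac14\int_0^\infty s\Theta(s)\dd s=\pi^2/12<1$, the Neumann series gives a bounded solution $\varphi\ge1$ of
\[
\varphi(r)=1+\frac14\int_0^\infty\frac{s^5\Theta(s)\varphi(s)}{\max(r,s)^4}\dd s.
\]
It is a smooth radial function, it solves $\varphi''+5\varphi'/r=-\Theta\varphi$, and $\varphi-1=O(r^{-4})$. We define
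\begin{equation}\label{eq:kappa}
\kappa=\frac14\int_0^\infty r^5\Theta\varphi\dd r>0,\qquad\chi=\frac{\xi^2\varphi}\Omega.
\end{equation}
Then $|\nabla^j\chi|\lesssim(1+r)^{4-j}$ for $j\le2$, and $\Delta(\xi^2(\varphi-1))=-G\chi/2$. Writing $\Delta^{-1}$ for convolution with $\frac1{2\pi}\log|\cdot|$, we obtain
\begin{equation}\label{eq:adjoint}
\Omega\chi+\Delta^{-1}(G\chi/2)=\xi^2.
\end{equation}

\begin{lemma}\label{lem:quad}
There are $C^1$ functions $J_k=O(\nu R^{9/2})$ on $(0,T_\nu]$ such that
\[
q_k=\kappa\,\nu t\,\frac{\bar S_k}{g_k}+\frac{\nu t}{2i\Gamma_k}\dot J_k+O(\nu^{3/2}R^6).
\]
\end{lemma}

\begin{proof}
We omit the index $k$. Let $\chi_R$ be $\chi$ times a radial cutoff at scale $R$, equal to one for $r\le R$ and to zero for $r\ge2R$. We set $J=\int\chi_R\rho=\int\chi_Rv$, so that $|J|\lesssim R^2\cA$, and we apply \eqref{eq:weak}. The terms $\Delta\chi_R-\frac\xi2\cdot\nabla\chi_R$ have zero angular mean and contribute $O(R^2\cA)$.

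In the self-interaction, the part quadratic in $G$ vanishes. After symmetrization, the part quadratic in $v$ is $O(\|\nabla^2\chi_R\|_\infty\cA^2)=O(\nu^2R^7)$. For the linear part we integrate by parts, using $\nabla G=-\xi G/2$ and $\xi^\perp\cdot\nabla\chi_R=2i\chi_R$. By \eqref{eq:adjoint} and \eqref{eq:tail},
\[
\int\bigl(v\,K*G+G\,K*v\bigr)\cdot\nabla\chi_R
=2i\int v\,\bigl[\Omega\chi_R+\Delta^{-1}(G\chi_R/2)\bigr]=2iq+O(\nu^8).
\]

By \eqref{eq:strain}, the term containing $U$ differs by $O(\nu^{1/2}R^6)$ from
\[
\int G\,\nabla^\perp\psi\cdot\nabla\chi=\frac12\int G\chi\Real(itS\xi^2)=-4\pi i\kappa t\bar S.
\]
Altogether, $t\dot J=2i\Gamma q/\nu-4\pi i\kappa t\bar S+O(\nu^{1/2}R^6)$, which is the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:PDE}]
Inserting Lemma~\ref{lem:quad} into \eqref{eq:center} gives
\[
\dot z=X(z)+(\nu t)^2Y(z)+(\nu t)^2B(z)\dot J+O(\nu^{5/2}R^7t^{-1/2}),
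\]
where $B(z)$ is a real-linear map with $|B|\lesssim\lambda^3$ and $|\nabla B|\lesssim\lambda^4$. We set $y=z-(\nu t)^2B(z)J$. Then $|y-z|\lesssim\nu^3R^5t^2$ and
\[
\dot y=X(y)+(\nu t)^2Y(y)+O(\nu^{5/2}R^7t^{-1/2}).
\]
We have $\nu^{5/2}R^7=o(\nu^{12/5})$. The $L^1$ error is at most $C(\cA+|y-z|/\varepsilon)=o(\nu^{9/10})$. The assertions about $d(y)$ follow from the definition of $T_\nu$.
\end{proof}

\section{A collapse connected to a burst}\label{sec:ODE}

We return to four vortices with $\sum_{j<k}g_jg_k=0$. We set $w_k=z_k-z_0$ and separate shape from size and orientation, as in McGehee's treatment of triple collision \cite{McG74}:
\[
\bx=(w_1/w_3,w_2/w_3)\in\R^4,\qquad Z=\log w_3=s+i\vartheta,\qquad\mathrm dt=e^{2s}\dd\tau.
\]
The fields $X$ and $Y$ are translation invariant, commute with rotations, and are homogeneous of degrees $-1$ and $-5$. Hence \eqref{eq:PV} becomes
\begin{equation}\label{eq:shape}
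\frac{\mathrm d\bx}{\mathrm d\tau}=\cX(\bx),\qquad\frac{\mathrm dZ}{\mathrm d\tau}=\cZ(\bx),
\end{equation}
and adding $Y$ to $X$ adds a term $e^{-4s}\cY(\bx)$ to the first equation. The Hamiltonian depends only on $\bx$. An equilibrium of $\cX$ is a self-similar motion, which collapses or expands according to the sign of $\Real\cZ$.

\begin{proposition}\label{prop:ODE}
There is a nonempty relatively open set $\mathscr U\subset\mathscr C$ on which the shape $P$ of $z^0$ has the following properties.
\begin{enumerate}
\item[(a)] The matrix $\mathsf M=D\cX(P)$ has a simple eigenvalue $\gamma>0$, and its other eigenvalues have real part less than $\gamma/2$. There are right and left eigenvectors $\be$ and $\Lambda$ for $\gamma$ with $\Lambda\be=1$ and $\Lambda\cY(P)>0$.
\item[(b)] The orbit with $\bh(\tau)=P+e^{\gamma\tau}\be+O(e^{2\gamma\tau})$ as $\tau\to-\infty$ converges to an equilibrium $Q$ as $\tau\to\infty$. We have $\mathrm d\cH(Q)\ne0$, and $Q$ is a hyperbolic sink in its level set of $\cH$.
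\item[(c)] The circulations are pairwise distinct, $\cH(P)<0$, and $\cZ(Q)=b_++i\varpi_+$ with $b_+,\varpi_+>0$.
\item[(d)] We have $\cZ(P)=-b_-+i\varpi_-$ with $\varpi_->0$ and $0<b_-<\gamma/4000$.
\end{enumerate}
\end{proposition}

These properties persist under small changes of the equilibrium $P$ and of the circulations, subject to $\sum_{j<k}g_jg_k=0$. Indeed, simple eigenvalues and local strong unstable manifolds vary continuously, and a hyperbolic sink persists together with a fixed neighborhood that it attracts. It therefore suffices to construct one example.

\subsection{A strong vortex with three satellites}

Let $\delta>0$ be small and $\eta=\delta^2$. We take $g_0=1$ and $g_k=\eta^2\mu_k$ for $k=1,2,3$, where
\[
\mu_1=1+\delta,\qquad\mu_2=1-\delta,\qquad\mu=\mu_1\mu_2,\qquad
\mu_3=-\frac{2+\eta^2\mu}{1+2\eta^2}.
\]
Then $\sum_{j<k}g_jg_k=0$. Relative equilibria of a strong vortex with weak satellites were studied in \cite{BHW12}, in terms of the pair potential
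\[
f(\theta)=\log|2\sin(\theta/2)|+\cos\theta.
\]
We write $w_k=w_3e^{\eta r_k+i\theta_k}$, with $r_3=\theta_3=0$ and
\[
\theta_1=\pi+\sigma+\mu_2\phi,\qquad\theta_2=\pi+\sigma-\mu_1\phi,
\]
and we define
\[
V(\phi,\sigma)=-f(2\phi)+\frac2{\mu_2}f(\theta_1)+\frac2{\mu_1}f(\theta_2).
\]
The variables $r_1,r_2$ range over a large bounded set, and $(\phi,\sigma)$ ranges over a compact rectangle in $\{\phi>0,\ \phi+|\sigma|<\pi\}$. There are no collisions in this region. In this section, $O(\cdot)$ denotes real-analytic functions that obey the stated bound together with their derivatives, uniformly for small $\delta$. A prime on a dynamical variable denotes $\eta^{-1}\mathrm d/\mathrm d\tau$.

With $j,k\in\{1,2,3\}$, the system \eqref{eq:PV} reads
\[
(\log w_k)'=\frac i\eta e^{-2\eta r_k}\Bigl[1+g_k+\sum_{j\ne k}g_j
\overline{\Bigl(\frac{w_k}{w_k-w_j}+\frac{w_k}{w_j}\Bigr)}\Bigr].
\]
The real part is $-\eta\sum_{j\ne k}\mu_jf'(\theta_k-\theta_j)+O(\eta^2)$, and the imaginary part is $\eta^{-1}-2r_k+O(\eta)$. We define $p:=\phi'=r_2-r_1+O(\eta)$ and obtain
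\begin{equation}\label{eq:reduced}
\begin{gathered}
\phi'=p,\qquad p'=-V_\phi+O(\eta),\qquad\sigma'=-\mu_1r_1-\mu_2r_2+O(\eta),\\
s'=\tfrac12\eta\mu V_\sigma+O(\eta^2),\qquad\vartheta'=\eta^{-1}+O(\eta).
\end{gathered}
\end{equation}

We place the center of vorticity at the origin. The conserved angular impulse $L=\sum g_k|z_k|^2$ equals $\mathcal Q(w,w)$, where
\[
\mathcal Q(w,\tilde w)=\sum_{k=1}^3g_k\bar w_k\tilde w_k
-\Bigl(\sum_{k=0}^3g_k\Bigr)^{-1}\Bigl(\sum_{k=1}^3g_k\bar w_k\Bigr)\Bigl(\sum_{k=1}^3g_k\tilde w_k\Bigr).
\]
Since $\mu_3=-2+\eta^2(4-\mu)+O(\eta^4)$, we have $L=\eta^3e^{2s}\ell$ with
\begin{equation}\label{eq:ell}
\ell=2\sum\mu_kr_k+\eta\Bigl[2\sum\mu_kr_k^2-4+\mu-2\sum_{j<k}\mu_j\mu_k\cos(\theta_j-\theta_k)\Bigr]+O(\eta^2).
\end{equation}
Thus $(\phi,p,\sigma,\ell)$ are coordinates for the shape, and $\ell'=-2s'\ell$.

On the invariant set $\{\ell=0\}$ we have $r_1=-\mu_2p/2+O(\eta)$ and $r_2=\mu_1p/2+O(\eta)$. The Hamiltonian satisfies
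\[
-\frac\cH{2\pi}=\eta^3\sum\mu_kr_k+\eta^4\sum_{j<k}\mu_j\mu_k\log\Bigl|2\sin\frac{\theta_j-\theta_k}2\Bigr|+O(\eta^5).
\]
Eliminating $\sum\mu_kr_k$ by \eqref{eq:ell}, we find on $\{\ell=0\}$ that
\begin{equation}\label{eq:E}
\cH=2\pi\eta^4\bigl[\mu(E+\tfrac12)-2\bigr],\qquad E=\tfrac12p^2+V+O(\eta).
\end{equation}
The first equality defines the exactly conserved quantity $E$.

\begin{lemma}\label{lem:monotone}
On $\{\ell=0\}$ there is a coordinate $\varsigma=\sigma+O(\eta^2)$ such that
\[
\varsigma'=\eta(\mu+O(\eta))p^2,\qquad E=W(\phi,\varsigma)+(\tfrac12+O(\eta))p^2,\qquad W=V+O(\eta).
\]
The equilibria in $\{\ell=0\}$ are the points with $p=W_\phi=0$. An equilibrium with $W_{\phi\phi}>0$ and $W_\varsigma>0$ is a hyperbolic sink in its level surface of $E$.
\end{lemma}

\begin{proof}
By \eqref{eq:virial}, $\mathcal Q(w,w')=0$. Since also $\mathcal Q(w,w)=0$, we may subtract $Z'w$ from $w'$. This gives
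\[
\sum_{k=1}^2\mu_k\bigl(e^{2\eta r_k}+O(\eta^2)\bigr)(\eta r_k'+i\theta_k')=0.
\]
We take the imaginary part, express $r_k$ through $(\phi,p,\sigma)$, and solve for $\sigma'$. The result is
\[
\sigma'=(\eta\mu p+A)\phi'+Bp',
\]
where $A$ and $B$ are $O(\eta^2)$ functions of $(\phi,p,\sigma)$.

We fix $\phi_0$ and define $\Sigma(\phi,p,\varsigma)$ by two ordinary differential equations:
\[
\Sigma(\phi_0,0,\varsigma)=\varsigma,\qquad
\Sigma_\phi=A(\phi,0,\Sigma)\ \text{ on }\{p=0\},\qquad\Sigma_p=B(\phi,p,\Sigma).
\]
Then $\Sigma=\varsigma+O(\eta^2)$, so $\sigma=\Sigma(\phi,p,\varsigma)$ is a change of coordinates. It gives $\Sigma_\varsigma\varsigma'=(\eta\mu p+A-\Sigma_\phi)p$. The function $A-\Sigma_\phi$ is $O(\eta^2)$ and vanishes at $p=0$. This proves the formula for $\varsigma'$.

Conservation of $E$ reads
\begin{equation}\label{eq:cons}
E_\phi p+E_pp'+E_\varsigma\varsigma'=0.
\end{equation}
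On $\{p=0\}$ it gives $E_pp'=0$. There $p'$ is analytic and not identically zero, so $E_p=0$. This proves the formula for $E$, with $W=E|_{p=0}$.

The terms of first order in $p$ in \eqref{eq:cons} give $p'=-W_\phi/E_{pp}$ on $\{p=0\}$, which identifies the equilibria. At an equilibrium, the terms of second order give $E_{pp}\partial_pp'=-\eta(\mu+O(\eta))W_\varsigma$. If $W_{\phi\phi}$ and $W_\varsigma$ are positive, the level surface is tangent to the $(\phi,p)$-plane. The linearization on that plane has positive determinant and negative trace.
\end{proof}

\subsection{The potential}

\begin{lemma}\label{lem:potential}
For small $\delta$ there are a bounded domain $\cD$ in the $(\phi,\varsigma)$-plane and a nondegenerate critical point $P_-\in\partial\cD$ of $W$ with the following properties.
\begin{enumerate}
\item[(i)] We have $W>W(P_-)$ on $\partial\cD\setminus\{P_-\}$. The vector $-\partial_\phi$ points strictly into $\cD$ at $P_-$.
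\item[(ii)] The equations $W_\phi=0$ and $W=W(P_-)$ have exactly one solution $Q_+\in\overline\cD$ with $\varsigma>\varsigma(P_-)$.
\item[(iii)] At $P_-$ we have $W<1$, $W_{\phi\phi}<0$ and $W_{\phi\varsigma}>0$. At $Q_+$ we have $W_{\phi\phi}>0$ and $W_\varsigma>0$. These inequalities, and the nondegeneracy of $P_-$, are uniform as $\delta\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first take $\delta=0$. With $x=\cos\phi\in[0,1)$ and $c=\cos\sigma$,
\[
V=-\tfrac12\log(1-x^2)-2x^2-4xc+2\log(x+c)+1+\log2.
\]
Its derivatives are
\begin{gather*}
V_x=\frac x{1-x^2}+\frac2{x+c}-4(x+c),\qquad V_c=\frac2{x+c}-4x,\\
V_{xx}=\frac{1+x^2}{(1-x^2)^2}-4-\frac2{(x+c)^2},\qquad V_{xc}=-4-\frac2{(x+c)^2}<0.
\end{gather*}
Thus $V_x$ vanishes on a graph $c=C(x)$, along which $x+c$ increases, and $V_x$ has the sign of $C(x)-c$. We have $C(0)=2^{-1/2}$ and $C(x)\to\infty$ as $x\to1$. Also $C>0$, because $x(1-x^2)V_x(x,0)=4x^4-5x^2+2>0$.

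Along the graph, $V_{xx}$ is strictly increasing and has the sign of $C'$. Hence $C'$ changes sign exactly once, at a point $x_f$. Along the graph, $V_c$ has negative derivative. It vanishes at $(x_*,c_*)$, where
\[
x_*^2=\frac{7-\sqrt{17}}8\in(0.35,0.36),\qquad c_*=\frac1{2x_*}-x_*\in(0,0.26).
\]
At this point $V_{xx}<1.36/0.64^2-4<0$, so $x_*<x_f$. The critical value satisfies $V_*<0.23-1.28+1.7<1$.

The derivative of $V$ along the graph is $V_cC'$. It is negative on $[0,x_*)$, has a simple zero at $x_*$, is positive on $(x_*,x_f)$, and is negative on $(x_f,1)$. Let $x^\sharp>x_f$ satisfy $C(x^\sharp)=c_*$. Then $V(x^\sharp,c_*)<V_*$, since $V_x(\cdot,c_*)<0$ on $(x_*,x^\sharp)$. The graph therefore meets the level $V_*$ at exactly one further point $(x_Q,c_Q)$. At that point $c_Q<c_*$, $V_{xx}>0$ and $V_c<0$.

These two points correspond to four points $P_\pm,Q_\pm$ of the $(\phi,\sigma)$-plane, labeled by the sign of $\sigma$. The points $P_\pm$ are nondegenerate saddles, and $\sigma(Q_-)<\sigma(P_-)$. At $P_-$ we have $V_{\phi\sigma}=\sin\phi\sin\sigma\,V_{xc}>0$, and at $Q_+$ we have $V_\sigma=-\sin\sigma\,V_c>0$. This gives the signs in (iii).

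For $x_1$ close to $1$, we set
\[
\cD_0=\{0<x<x_1,\ c>C(\min(x,x_f))\}\subset(0,\tfrac\pi2)\times(-\tfrac\pi2,\tfrac\pi2).
\]
Then $V>V_*$ on $\partial\cD_0\setminus\{P_\pm\}$. We have proved this on the graph. On the side $x=0$ we use $V_c>0$, on the sides $c=C(x_f)$ we use $V_x\ge0$, and on $x=x_1$ the potential is large. The points $P_\pm$ are nondegenerate minima of $V$ along the boundary, and $-\partial_\phi$ points inward there.

We now take $\delta>0$ and keep the letter $V$ for the potential just studied. Since $\eta=\delta^2$,
\[
W=V+\delta\bigl[2f(\pi+\varsigma+\phi)-2f(\pi+\varsigma-\phi)-\phi V_\sigma\bigr]+O(\delta^2).
\]
At $P_+$, half of the bracket equals
\[
\log\frac{x_*+c_*}{1+\cos(\sigma-\phi)}+2\sin\sigma\sin\phi>\log\frac1{4x_*}+1.5>0.
\]
At $P_-$ it has the opposite value. The two saddles move by $O(\delta)$ to critical points of $W$, which we still call $P_\pm$. It follows that $W(P_+)-W(P_-)\ge c_0\delta$ for some $c_0>0$.

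Let $\cD$ be $\cD_0$ translated by the displacement of $P_-$. Near $P_-$, the restriction of $W$ to $\partial\cD$ is strictly convex with a critical point at $P_-$. Near $P_+$ it is also uniformly convex, and $\partial\cD$ passes within $O(\delta)$ of the critical point $P_+$. Its minimum there is therefore $W(P_+)+O(\delta^2)>W(P_-)$. On the rest of the boundary, (i) follows by continuity.

By compactness, the solutions of the equations in (ii) lie near $P_\pm$ or $Q_\pm$. There is exactly one near each of $Q_\pm$, because the Jacobian $V_{\phi\phi}V_\sigma$ does not vanish there. Along the curve $\{W_\phi=0\}$, the function $W$ is strictly convex near $P_\pm$, with minima at these points. Hence there is no solution near $P_+$, and none near $P_-$ other than $P_-$. This proves (ii).
\end{proof}

\subsection{The connecting orbit}

\begin{proof}[Proof of Proposition~\ref{prop:ODE}]
We regard $P_-$ and $Q_+$ as equilibria with $p=\ell=0$. We first verify (a)--(c) for $P=P_-$ and $Q=Q_+$, when $\delta$ is small.

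At $\delta=0$, the shape equations are $\phi'=p$, $p'=-V_\phi$, $\sigma'=-\ell/2$, $\ell'=0$. The eigenvalues at $P_-$ are $\pm\gamma_0,0,0$, with $\gamma_0^2=-V_{\phi\phi}$. A right eigenvector for $\gamma_0$ is $\be=-\partial_\phi-\gamma_0\partial_p$. The left eigenvector with $\Lambda\be=1$ satisfies
\begin{equation}\label{eq:left}
\Lambda\partial_\sigma=\frac{V_{\phi\sigma}}{2\gamma_0^2}>0.
\end{equation}

To compute $\cY$ we take $|w_3|=1$. For $k\ge1$ we have $S_k=w_k^{-2}+O(\eta^2)$, so \eqref{eq:Y} gives
\[
Y_0=O(1),\qquad Y_k=\frac{i\kappa\,w_k}{\eta^2\mu_k|w_k|^6}+O(1).
\]
For $k=1,2$, the $\theta_k$-component of $\cY$ is thus $\kappa\eta^{-2}(\mu_k^{-1}-\mu_3^{-1}+O(\eta))$, and the $r_k$-component is $O(\eta^{-1})$. Hence
\[
\cY=\frac{3\kappa}{2\eta^2}\bigl(\partial_\sigma+O(\delta)\bigr).
\]
Together with \eqref{eq:left}, this proves (a).

The eigenvalue $\gamma$ also belongs to the system restricted to $\{\ell=0\}$, so $\bh$ lies in that set. Along $\bh$ we have $E=W(P_-)$, and $\varsigma>\varsigma(P_-)$ by Lemma~\ref{lem:monotone}. The projection of $\bh$ to the $(\phi,\varsigma)$-plane starts in $\cD$ and satisfies $W\le W(P_-)$. By Lemma~\ref{lem:potential}(i) it stays in $\cD$, and conservation of $E$ bounds $p$. Since $\varsigma$ is monotone, the forward limit set of $\bh$ is an invariant subset of $\{p=0\}$. It therefore consists of equilibria, and by Lemma~\ref{lem:potential}(ii) it is $\{Q_+\}$.

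At $Q_+$ we have $s'>0$, by \eqref{eq:reduced} and Lemma~\ref{lem:potential}(iii). Lemma~\ref{lem:monotone} gives two stable eigenvalues, and $\ell'=-2s'\ell$ gives the third. Since $W_\varsigma\ne0$, also $\mathrm d\cH\ne0$. This proves (b). Property (c) follows from \eqref{eq:reduced}, \eqref{eq:E} and $W(P_-)<1$.

It remains to arrange (d). The equilibria near $P_-$ in $\{\ell=0\}$ form the curve $p=W_\phi=0$. By \eqref{eq:reduced} and the nondegeneracy of the saddle, $s'$ has a simple zero on this curve near $P_-$. At that zero the configuration rotates rigidly, so $\mathrm d\cH$ is a multiple of $\mathrm dL$. The zero is thus a critical point of $E$, and must be $P_-$ itself.

We now fix $\delta$ and choose an equilibrium $P$ with $s'<0$ so close to $P_-$ that (a)--(c) persist and $b_-<\gamma/4000$. We have $\varpi_->0$ by \eqref{eq:reduced}. The centered configuration with shape $P$ and $|w_3|^2=2b_-$ belongs to $\mathscr C$.
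\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of the main theorem]
Let $(\Gamma,z^0)\in\mathscr U$, and let $y=y^\nu$ be the curve of Proposition~\ref{prop:PDE}. We have $e^{2s(0)}=2b_-$ and $\beta_-=\varpi_-/(2b_-)$, and we set
\[
a=\frac{2b_-}\gamma,\qquad\beta_+=\frac{\varpi_+}{2b_+}.
\]
We express $y$ in the variables $(\bx,Z,\tau)$. Until Step 3 we work on the maximal interval on which $t\le T_\nu$, $\tau\le|\log\nu|^2$, and $\bx$ stays in a fixed compact collision-free neighborhood of the closure of $\bh$. There $e^s\asymp d(y)\gtrsim\nu^{1/1600}$. Since $\mathrm d\tau=e^{-2s}\dd t$, Proposition~\ref{prop:PDE} gives
\begin{equation}\label{eq:perturbed}
\frac{\mathrm d\bx}{\mathrm d\tau}=\cX(\bx)+\nu^2t^2e^{-4s}\cY(\bx)+\mathcal R,\qquad\bx(0)=P,
\end{equation}
with
\begin{equation}\label{eq:forcing}
\int|\mathcal R|\dd\tau\le\nu^{7/3},\qquad
\int\Bigl(\nu^2e^{-4s}+\Bigl|\frac{\mathrm dZ}{\mathrm d\tau}-\cZ(\bx)\Bigr|\Bigr)\dd\tau\le\nu^{1.99}.
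\end{equation}

\medskip\noindent\emph{Step 1: departure from the collapse.}
Define $\tau_1$ by $e^{\gamma\tau_1}=\nu^{-1}$. By Proposition~\ref{prop:ODE}(a),
\[
e^{\tau\mathsf M}=e^{\gamma\tau}\be\Lambda+O(e^{\gamma\tau/2})\qquad(\tau\ge0).
\]
Duhamel's formula, \eqref{eq:forcing} and a continuity argument give $|\bx-P|\lesssim\nu^{1.99}e^{\gamma\tau}$ for $\tau\le\tau_1$. On this interval it follows that
\[
s=s(0)-b_-\tau+O(\nu^{0.99}),\qquad t=1-e^{-2b_-\tau}+O(\nu^{0.99}).
\]
We insert these expansions into Duhamel's formula at time $\tau_1$. The terms quadratic in $\bx-P$ contribute $O(\nu^{1.98})$. The remainder $\mathcal R$ contributes $O(\nu^{4/3})$, and the part $O(e^{\gamma\tau/2})$ of the propagator contributes $O(\nu^{1.49})$. Since $4b_-<\gamma/2$, the main integral may be extended to infinity at a cost $O(\nu^{3/2})$. We obtain
\[
\bx(\tau_1)=P+\mathfrak m\,\nu\,\be+O(\nu^{4/3}),\qquad
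\mathfrak m=\frac{\Lambda\cY(P)}{4b_-^2}\int_0^\infty(1-e^{-2b_-\tau})^2e^{(4b_--\gamma)\tau}\dd\tau>0.
\]

\medskip\noindent\emph{Step 2: following the connecting orbit.}
Define $\tau_\nu$ by $e^{-\gamma\tau_\nu}=\mathfrak m\nu^2$, and set $\mathbf u(\tau)=\bx(\tau)-\bh(\tau-\tau_\nu)$. Step 1 gives $|\mathbf u|\lesssim\nu^{0.99}$ for $\tau\le\tau_1$, and $|\mathbf u(\tau_1)|\lesssim\nu^{4/3}$.

The orbit $\bh$ converges exponentially at both ends. By Proposition~\ref{prop:ODE}(b), the matrix $e^{\tau D\cX(Q)}$ is bounded for $\tau\ge0$. The linearized flow along $\bh(\cdot-\tau_\nu)$ from $\tau'$ to $\tau\ge\tau'$ therefore has norm at most $C\mathsf g(\tau)/\mathsf g(\tau')$, where
\[
\mathsf g(\tau)=\min(e^{\gamma(\tau-\tau_\nu)},1),\qquad\mathsf g(\tau_1)=\mathfrak m\nu.
\]
By \eqref{eq:perturbed} and \eqref{eq:forcing}, the function $\mathsf u=|\mathbf u|/\mathsf g$ satisfies $\mathsf u(\tau)\lesssim\nu^{1/3}+\int_{\tau_1}^\tau\mathsf u^2$. Since $\tau\le|\log\nu|^2$, a continuity argument gives
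\begin{equation}\label{eq:shadow}
|\bx(\tau)-\bh(\tau-\tau_\nu)|\lesssim\nu^{1/3}
\end{equation}
on the whole interval. Integration of the equation for $Z$ yields
\begin{equation}\label{eq:Z}
Z(\tau)=Z(0)+\cZ(P)\tau_\nu+\mathsf Z(\tau-\tau_\nu)+O(\nu^{1/4}),
\end{equation}
where $\mathsf Z(\tau)=\cZ(P)\tau+\int_{-\infty}^\tau(\cZ(\bh)-\cZ(P))$. This function does not depend on $\nu$. It equals $\cZ(P)\tau+O(e^{\gamma\tau})$ for $\tau\le0$, and $\cZ(Q)\tau+Z_1+o(1)$ as $\tau\to\infty$, for some constant $Z_1$.

\medskip\noindent\emph{Step 3: the size of the configuration.}
Since $e^{-b_-\tau_\nu}\asymp\nu^a$, formula \eqref{eq:Z} gives
\begin{equation}\label{eq:size}
e^s\asymp\nu^ae^{b_\pm|\tau-\tau_\nu|}\qquad\text{for }\pm(\tau-\tau_\nu)\ge0.
\end{equation}
By \eqref{eq:shadow}, the shape never reaches the boundary of the chosen neighborhood. By \eqref{eq:size}, the condition $t\le T$ forces $\tau\lesssim|\log\nu|$. Our interval therefore ends at $t=T_\nu$. Since $d(y)\gtrsim\nu^a$ and $a<1/2000$, the second alternative in Proposition~\ref{prop:PDE} is impossible. Hence $T_\nu=T$, and \eqref{eq:mainL1} follows.

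By \eqref{eq:Z},
\[
t(\tau_\nu)=\int_0^{\tau_\nu}2b_-e^{-2b_-\tau}\bigl(1+O(e^{\gamma(\tau-\tau_\nu)}+\nu^{1/4})\bigr)\dd\tau=1+O(\nu^{2a}).
\]
Integration of \eqref{eq:size} gives $|t-t(\tau_\nu)|+\nu^{2a}\asymp e^{2s}$. This proves \eqref{eq:maindist}.

\medskip\noindent\emph{Step 4: the phase.}
By \eqref{eq:virial} and Proposition~\ref{prop:PDE}, $\sum g_ky_k=O(\nu)$. Since $(\sum g_k)^2=\sum g_k^2\ne0$, it suffices to follow the relative positions. Fix a small $\epsilon>0$. For $t\le1-\epsilon$ the time $\tau$ is bounded, and Step 1 gives $y\to z^-$ uniformly. For $|t-1|\le\epsilon$, the curves $y$ and $z^\pm$ are $O(\sqrt\epsilon+\nu^a)$.

For $1+\epsilon\le t\le T$ we have $\tau-\tau_\nu\to\infty$ uniformly. Hence \eqref{eq:shadow} and \eqref{eq:Z} give $\bx\to Q$ and $e^{2s}=2b_+(t-1)+o(1)$. In the combination $\vartheta-2\beta_+s$, the term $\cZ(Q)(\tau-\tau_\nu)$ cancels. Thus
\[
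\vartheta-2\beta_+s=2(\beta_-+\beta_+)b_-\tau_\nu+c_1+o(1)=\theta_\nu+c_2+o(1),
\]
where $c_1,c_2$ do not depend on $\nu$, $t$ or $T$. Consequently
\[
y_3-y_0=e^{i\theta_\nu}e^{ic_2}\bigl(2b_+(t-1)\bigr)^{1/2+i\beta_+}+o(1).
\]
Let $\zeta$ be the centered configuration with shape $Q$ and $\zeta_3-\zeta_0=e^{ic_2}(2b_+)^{1/2+i\beta_+}$. Then $z^+$ solves \eqref{eq:PV}, and $y-e^{i\theta_\nu}z^+\to0$ uniformly on $[1+\epsilon,T]$. Letting $\epsilon\to0$ proves \eqref{eq:mainlimit}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nolimit}]
For $t\le1$, the claim follows from \eqref{eq:mainL1} and \eqref{eq:mainlimit}. For $t>1$, the same estimates show that $\omega^\nu(t)-\sum\Gamma_k\delta_{e^{i\theta_\nu}z_k^+(t)}$ tends weakly to zero. The circulations are pairwise distinct, so different rotations give different measures. The function $\theta_\nu$ takes every value modulo $2\pi$ at arbitrarily small $\nu$.
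\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:energy}]
The sign of $\cH(z^0)$ is part of Proposition~\ref{prop:ODE}(c). For the limits we use the energy balance as in \cite{Ng3}. We write $N=N_\nu$, $h=h_\nu$, and
\[
\mathscr E_N(t)=\frac1{2(2\pi)^2}\int_{|\xi|>N}\frac{|\widehat{\omega^\nu}|^2}{|\xi|^2}\dd\xi.
\]
By Lemma~\ref{lem:rearr}, $\nu\|\omega^\nu\|_2^2\lesssim1$ near $t=1$. Hence $\frac{\mathrm d}{\mathrm dt}\mathscr E_N=-\Pi_N^\nu+O(1)$, and it suffices to show that $\mathscr E_N(1)-\mathscr E_N(1\pm h)\to\cH(z^0)$.

We replace $\omega^\nu$ by the sum of Gaussians in \eqref{eq:mainL1}. Using the $L^1$ bound for $|\xi|\le\nu^{-1}$ and the $L^2$ bounds for $|\xi|>\nu^{-1}$, we make an error $O(\nu^{9/10}|\log\nu|)$. Integration in the angle gives
\[
\mathscr E_N(t)=\frac1{4\pi}\int_N^\infty e^{-2\nu tq^2}
\Bigl[\sum_k\Gamma_k^2+2\sum_{j<k}\Gamma_j\Gamma_k\mathrm J_0(q|y_j-y_k|)\Bigr]\frac{\mathrm dq}q+o(1),
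\]
where $\mathrm J_0$ is the Bessel function. The contribution of the first sum varies by $O(h)$ on $[1-h,1+h]$.

Since $\sum_{j<k}\Gamma_j\Gamma_k=0$ and all distances are comparable to $d=d(y)$, the second sum is $O(\min((qd)^2,(qd)^{-1/2}))$. At $t=1\pm h$ we have $Nd\to\infty$ by \eqref{eq:maindist}, so its contribution tends to zero. At $t=1$ we have $Nd\to0$ and $\nu/d^2\to0$. By Frullani's formula, its contribution is then
\[
\frac1{2\pi}\int_0^\infty\sum_{j<k}\Gamma_j\Gamma_k\mathrm J_0(q|y_j-y_k|)\frac{\mathrm dq}q+o(1)=\cH(y(1))+o(1).
\]
Finally, $\cH(y(1))\to\cH(z^0)$ by \eqref{eq:shadow}, because $\cH$ is constant along $\bh$.
\end{proof}

\end{document}
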